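# Local Complexity and Spectrum of the Generalized Pinwheel Tilings

Claude

*Autonomous unpublished manuscript*

**Abstract**

We settle the two conjectures in Sadun's paper on the generalized pinwheel tilings $Til(z)$. For rational $z$, the tiles meet in finitely many ways exactly when $z$ is an integer, $1/3$ or $14/5$. This is the conjectured list with one additional entry. When the sizes and the orientations of the tiles are both continuously distributed, the spectrum is purely absolutely continuous, as conjectured. Continuity of the sizes cannot be dropped: we prove that the pinwheel tiling of Conway and Radin has purely singular continuous spectrum. In particular, its diffraction has no absolutely continuous component.

## §1. Introduction

Sadun [Sa] extended the pinwheel substitution of Conway and Radin [R1] to all right triangles. The resulting tilings $Til(z)$ have finitely many sizes of tiles when $z$ is rational, and finitely many orientations when the angle $\theta$ of the triangle is a rational multiple of $\pi$. The pinwheel itself is $Til(1)$. His paper leaves two conjectures, one about local patterns and one about spectra.

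The first concerns rational $z$. Sadun proved that tiles meet in infinitely many ways in $Til(1/2)$, and in finitely many ways in $Til(2)$ and $Til(1/3)$. He conjectured that the number of ways is finite exactly when $z$ is an integer or $1/3$. We show that this is correct for every rational number except $14/5$. The deciding property is whether the area expansion factor is a Pisot number. That a Pisot condition prevents slippage is an idea of Danzer [Da] and of Frank and Robinson [FR], and we adapt their argument. The converse and the list of Pisot cases are what we add.

The second conjecture is that the spectrum is purely absolutely continuous when $z$ and $\theta/\pi$ are both irrational. We prove it. The dynamics of tilings with infinitely many sizes was developed by Frank and Sadun [FS] and by Smilansky and Solomon [SS], who study continuous inflation as a semiflow. Here inflation, rotation and translation combine into a measure-preserving action of the similarity group. A classical argument from representation theory [Ma] then determines the spectral type.

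It is natural to ask whether continuously distributed orientations would suffice. The test case is the pinwheel. Its spectrum and diffraction are rotationally invariant, and so have no nontrivial atoms [R2, MPS], but their type has remained unknown (see [Ko]). Numerical work suggested an absolutely continuous component [BFG, GD], and Grimm asked whether there is one [Ad, §2.3]. We prove that there is none.

That proof takes up most of the paper. It uses the rotated square lattices that carry the tiles, as in [BFG], and the method of coincidences of Dekking [De] and Solomyak [So]. The new point is that the orientations of two overlapping supertiles behave, under subdivision, like coalescing random walks. They merge fast enough that a large supertile stays correlated with a periodic pattern of much smaller period. An absolutely continuous spectrum does not allow this.

In §2 we fix notation. In §3 we classify the rational tilings by local complexity, and in §4 we find the spectrum of the irrational ones. In §5 we prove the coalescence estimate for the pinwheel, and in §6 we apply it. In §7 we list what remains open.

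## §2. Definitions and constructions

Let $PQR$ be a triangle with hypotenuse $PR=1$ and angle $\theta$ at $P$. Its *short leg* is $QR=a=\sin\theta$ and its *long leg* is $PQ=b=\cos\theta$, whichever is actually longer. Let $F$ be the foot of the altitude from $Q$, and let $M,N,K$ be the midpoints of $PQ,PF,QF$. The five *daughters* of $PQR$, with vertices in corresponding order, are

$$PNM,\quad FNM,\quad MKF,\quad MKQ,\quad QFR. \tag{2.1}$$

The first four (type B) have ratio $b/2$, and the last (type A) has ratio $a$. Put $z=\ln a/\ln(b/2)$.

A *hierarchy* is a sequence of triangles exhausting the plane, each a daughter of the next, together with all their descendants. Its *cut at $h$* is the tiling by the maximal triangles with hypotenuse at most $h$. Up to scale, the tilings $Til(z)$ are the cuts at 1. A *supertile* is a triangle of the hierarchy, subdivided into tiles.

A tiling has *finite local complexity* if its pairs of tiles sharing a boundary segment fall into finitely many congruence classes.

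The *tiling space* is the closure of the set of translates of a tiling in the local topology. Given an invariant probability measure, translations act on $L^2$ by unitary operators $U_v$. The spectral measure $\sigma_f$ of a function $f$ is defined by

$$\langle U_vf,f\rangle=\int e^{2\pi i\xi\cdot v}\,d\sigma_f(\xi).$$

We say that the spectrum has a given type if $\sigma_f$ has that type for every $f$ of mean zero. Suppose a point is marked in each tile. The diffraction measure of the marked points, multiplied by the squared modulus of the Fourier transform of a test function, is one of the $\sigma_f$ [Dw]. Away from the origin it therefore inherits the type of the spectrum.

The letters $C$ and $c$ denote positive constants that may change from line to line.

## §3. Slippage in rational tilings

Let $z=p/q$ in lowest terms, and write $a=r^p$, $b/2=r^q$. We normalize all hypotenuses to be powers of $r$. Since $p$ and $q$ are coprime, every tiling contains supertiles of hypotenuse $r^{-n}$ for all $n\ge0$. Put

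$$\lambda=r^{-2},\qquad x=\lambda^{-q}=b^2/4,\qquad y=\lambda^{-p}=a^2,\qquad\text{so that}\quad 4x+y=1. \tag{3.1}$$

Thus $\lambda$ is an algebraic integer, and none of its conjugates has modulus one. It is a *Pisot number* if all its other conjugates have modulus less than one.

**Theorem 1:** *$Til(p/q)$ has finite local complexity if and only if $\lambda$ is a Pisot number.*

*Proof:* Orient each hypotenuse from $P$ to $R$, and count the midpoint of the long leg as a vertex. By (2.1), a hypotenuse, parametrized by $[0,1]$, is a union of five hypotenuses of descendants. They are parametrized by

$$xt,\qquad x+xt,\qquad 3x-xt,\qquad 4x-xt,\qquad 4x+yt\qquad(0\le t\le1). \tag{3.2}$$

Starting from $[0,h]$, apply this rule repeatedly to every piece longer than 1, and let $V(h)$ be the resulting set of endpoints. This is the set of vertices of tiles along the hypotenuse of a supertile, when that hypotenuse has length $h$.

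The interior edges of (2.1) consist of six segments: $MN$, the two halves of $MK$, and $KF$, $KQ$, $MF$. Each is the hypotenuse of a descendant on both of its sides. The two orientations agree except on $KQ$ and $MF$. Two adjacent tiles meet along one of these segments in their smallest common ancestor. Their relative position is fixed, up to finitely many choices, by the offset between their vertices. Also, $MF$ occurs with every length $r^{-n}$. Hence finite local complexity is equivalent to finiteness of

$$\mathcal D=\{v+v'-h:\ h=r^{-n},\ n\ge0,\ v,v'\in V(h)\}\cap[-1,1].$$

Suppose that $\lambda$ is Pisot. Following the nested pieces that lead to a vertex shows that each element of $\mathcal D$ is a finite sum $r^{-e}\sum_{k\ge0}d_k\lambda^k$. Here $e\in\{0,1\}$, and the $d_k$ lie in a fixed finite subset of $\mathbb Z[\lambda^{-1}]$. After multiplication by $r^e$ and a fixed power of $\lambda$, these numbers are bounded algebraic integers in $\mathbb Q(\lambda)$. Their other conjugates are bounded by geometric series. So $\mathcal D$ is finite.

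Now suppose that $\lambda$ has a conjugate $\lambda'\ne\lambda$ with $|\lambda'|>1$, and denote the corresponding embedding by a prime. Let $V\subset[0,1]$ be the dense set of all endpoints generated by (3.2), and put $f(v)=v'$ on $V$. By a geometric series, $f$ is bounded. By self-similarity, it varies by at most $C|\lambda'|^{-k}$ on a piece of length $\lambda^{-k}$. Thus $f$ extends continuously to $[0,1]$, and it intertwines each map in (3.2) with the conjugate map.

Assume that $\mathcal D$ is finite. Given $t\in[0,1]$, choose $v_1,v_2\in V(\lambda^k)$ within $1/2$ of $t\lambda^k$ and $(1-t)\lambda^k$. The conjugate of $v_1+v_2-\lambda^k$ is bounded independently of $k$. Dividing it by $\lambda'^k$ and letting $k\to\infty$ gives

$$f(t)+f(1-t)=1.$$

Using this symmetry in (3.2), we get for $j=0,1,2,3$

$$f(jx+xt)=jx'+x'f(t),\qquad f(4x+yt)=4x'+y'f(t).$$

Reflecting these identities gives

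$$f(y+jx+xt)=y'+jx'+x'f(t),\qquad f(yt)=y'f(t).$$

Therefore $f(t+y)-f(t)=y'$ on $[0,4x]$, and $f(t-4x)-f(t)=-4x'$ on $[4x,1]$. The map $t\mapsto t+y \pmod 1$ preserves Lebesgue measure, so integration yields $4xy'=4x'y$. By (3.1), $y'=y$ and $x'=x$. Since $p$ and $q$ are coprime, $\lambda'=\lambda$, a contradiction. ∎

To list the Pisot cases we use two classical results.

* The two smallest Pisot numbers are the root $\rho=1.3247\ldots$ of $t^3-t-1$ and the root $1.3802\ldots$ of $t^4-t^3-1$ [Si].
* With the single exception $1.5617\ldots$, each Pisot number below the golden mean satisfies $t^k(1+t-t^2)=1$ or $t^k(1+t-t^2)=t^2-1$ for some $k\ge1$ [DP].

**Theorem 2:** *$Til(p/q)$ has finite local complexity if and only if $q=1$, $p/q=1/3$ or $p/q=14/5$.*

*Proof:* If $p=q=1$, then $\lambda=5$. If $p>q=1$, Rouché's theorem puts $p-1$ roots of $t^p-4t^{p-1}-1$ in the unit disk, so $\lambda$ is Pisot.

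If $p<q$, all roots of $t^q-t^{q-p}-4$ lie outside the unit disk. Then $\lambda$ is Pisot only if it is an integer. The equation $\lambda^{q-p}(\lambda^p-1)=4$ then forces $\lambda=2$ and $p/q=1/3$.

Let $p>q\ge2$ and $n=p-q$, and suppose that $\lambda$ is Pisot. We have

$$\lambda^n(\lambda^q-4)=1, \tag{3.3}$$

so $\lambda$ and $\lambda^q-4$ are units, and $4<\lambda^q<5$. If $q$ were even, $\lambda^{q/2}+2$ would be a unit with all its conjugates outside the unit disk. So $q$ is odd. Since $\rho^6>5$, either $q=3$ or $q=5$.

If $q=5$, then $\lambda<5^{1/5}<1.38$, so $\lambda=\rho$. Now $\rho^9=3\rho^2+4\rho+2$ and $\rho^{14}=12\rho^2+16\rho+9$. Hence $\rho^{14}=4\rho^9+1$, and $\rho$ satisfies (3.3) exactly when $n=9$. This is the case $p/q=14/5$.

It remains to exclude $q=3$, where $n$ is not a multiple of 3. Put $\gamma=4^{1/3}$, so that $\gamma<\lambda<1.71$. The solution of (3.3) decreases with $n$. It is the golden mean for $n=3$, and it is below $1.6$ for $n=7$. Consequently:

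| $n$ | $1,2$ | $4,5$ | $7$ | $8$ |
|---|---|---|---|---|
| $\lambda^n$ lies in | $(1,3)$ | $(6,12)$ | $(25,27)$ | $(27,47)$ |

Let $\lambda_2,\dots,\lambda_d$ be the other conjugates. There is at least one, since $\lambda$ is a unit. Taking norms in (3.3) gives

$$\lambda^n=\prod_{j\ge2}|4-\lambda_j^3|,$$

with every factor in $(3,5)$. Equation (3.3) has one solution in $(-1,1)$ if $n$ is odd, and none if $n$ is even.

* If $d=2$, then $\lambda^n\in(3,5)$.
* If $d=3$, the conjugates are nonreal, of modulus $\lambda^{-1/2}$. Both factors lie in $(3.5,4.5)$, so $\lambda^n\in(12,21)$.
* If $d=4$, then $n$ is odd and $\lambda^n>27$.
* If $d\ge5$, then $\lambda^n>81$.

Comparison with the table gives $n\ge10$. Thus $\lambda^3<4+\gamma^{-10}$, and $\lambda<1.589$.

On $[\gamma,1.589]$ we have $0.064<1+t-t^2<0.068$ and $1.5<t^2-1<1.53$. The product $t^k(1+t-t^2)$ is below $0.7$ for $k\le5$, in $(1.02,1.1)$ for $k=6$, and above $1.6$ for $k\ge7$. By [DP], this interval contains no Pisot number. ∎

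**Remark:** The exceptional triangle has $\sin\theta=\rho^{-7}$, so $\theta\approx8.03^\circ$. Its population matrix has five eigenvalues outside the unit circle, but four of them are not conjugate to $\lambda$ and cause no slippage. Trinomials with cubic factors were studied in [Br, Tv], and we claim no novelty for the identity $\rho^{14}=4\rho^9+1$.

## §4. The spectrum of irrational tilings

In this section $z$ and $\theta/\pi$ are irrational. Let $\alpha=-\ln a$ and $\beta=-\ln(b/2)$. A triangle has *size* $s$ if its hypotenuse is $e^{-s}$.

Let $\nu$ be the law of a random triangle containing the origin, chosen as follows. Its size has density proportional to $a^2\mathbf 1_{[0,\alpha)}+b^2\mathbf 1_{[0,\beta)}$. Its orientation is independent and uniform in $O(2)$. The origin is uniformly placed in it.

We use the area-weighted form of [Sa, Theorem 9]: *if $x$ is uniform in a supertile whose hypotenuse tends to infinity, then the tile containing $x$, translated by $-x$, converges in law to $\nu$.*

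**Theorem 3:** *If $z$ and $\theta/\pi$ are irrational, the tiling space of $Til(z)$ is uniquely ergodic. Its maximal spectral type on the functions of mean zero is Lebesgue measure on $\mathbb R^2$. In particular, the spectrum is purely absolutely continuous.*

*Proof:* By scaling, the triangle containing $x$ in the cut at $e^u$ converges in law to the dilate $\nu_u$ of $\nu$ by $e^u$. This triangle determines the corresponding triangles of all finer cuts, by a map that is continuous almost everywhere. So the laws $\nu_u$ are consistent, and they define a probability measure $\mu$ on hierarchies.

By construction, $\mu$ is invariant under rotations and dilations. A translation by $v$ changes $\nu_u$ by $O(|v|e^{-u})$ in total variation. Letting $u\to\infty$ shows that $\mu$ is translation invariant as well.

In any tiling of the class, a large disk is a union of large supertiles, apart from a small fraction of its area. Averages over disks therefore converge, uniformly in the center, to integrals against the image of $\mu$. This proves unique ergodicity.

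Next we show that a tiling determines its hierarchy. Take $0<t<\min(\alpha,\beta,|\alpha-\beta|)$. To recover the cut at $e^t$ we must locate the triangles with size in $[-t,0)$. Since $a\neq b$, each is determined by its A daughter.

* If $\alpha>\beta$, these A daughters are exactly the tiles of size at least $\alpha-t$.
* If $\beta>\alpha$, the corresponding B daughters are exactly the tiles of size at least $\beta-t$. By (2.1), the A daughters are the other tiles that border a short leg of one of these.

Iterating recovers every cut. Thus rotations and dilations act on the tiling space, preserving the measure.

For each $g\in\mathbb C^*$ we obtain a unitary operator that fixes the constants and conjugates $U_v$ to $U_{gv}$. Let $\sigma$ be a finite measure of maximal spectral type on the functions of mean zero. Its family of null sets is invariant under $\mathbb C^*$, and $\sigma(\{0\})=0$ by ergodicity. For a Borel set $E\subset\mathbb C^*$, Fubini's theorem shows that $\int\sigma(gE)\,dg$ vanishes exactly when $E$ has Haar measure zero. By invariance, the integral vanishes exactly when $\sigma(E)=0$. So $\sigma$ is equivalent to Lebesgue measure. ∎

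## §5. Coincidences in the pinwheel tiling

From now on $z=1$ and $\tan\theta=1/2$, so $\theta/\pi$ is irrational. We identify the plane with $\mathbb C$ and call every triangle of a hierarchy a tile.

The tile $(Q,u,\epsilon)$, with *sign* $\epsilon=\pm1$, has vertices $P=Q-2u$, $Q$ and $R=Q+\epsilon iu$. It has *generation* $k$ if $|u|=5^{-k/2}$. With $v=u/(2-i)$, the daughters of $(Q,u,+)$ are

$$\begin{gathered}(Q+(2i-2)v,\,v,\,-),\qquad (Q+(2i-2)v,\,-v,\,+),\\ (Q+iv,\,v,\,+),\qquad (Q+iv,\,v,\,-),\qquad (Q+2iv,\,iv,\,-).\end{gathered} \tag{5.1}$$

The rule for negative tiles is the mirror image.

For $j\equiv k \pmod 2$, let $\Lambda_{k,j}=5^{-k/2}e^{ij\theta}\mathbb Z[i]$. A tile of generation $k$ is a *lattice tile of class $j$* if $Q$ and $u$ belong to $\Lambda_{k,j}$. Its daughters are then lattice tiles of class $j+\epsilon$.

**Theorem 4:** *There are a constant $C$ and infinitely many integers $L$ with the following property. Let $A$ and $B$ be lattice tiles of generation 0 whose classes differ by $d$. Then the part of $A\cap B$ not covered by common descendants of generation $3L^2$ has area at most $C(|d|+\ln L)/L$.*

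The proof needs five lemmas. For a tile $\tau$ of generation 0 and a point $x\in\tau$, let $\epsilon_k(x)$ be the sign of the descendant of generation $k$ containing $x$. Define the *height* $h_k^\tau=\epsilon_0+\dots+\epsilon_{k-1}$. Modulo $\pi/2$, the legs of that descendant make an angle $h_k^\tau\theta$ with the legs of $\tau$, and its hypotenuse makes an angle $(h_k^\tau\pm1)\theta$. For uniformly distributed $x$, the signs form a Markov chain that changes state with probability $3/5$.

**Lemma 1:** *For each rectangle $E\subset\tau$, the mean of $h_k^\tau$ over $E$ converges as $k\to\infty$. The limit $H^\tau(E)$ depends continuously on $\tau$ and $E$. If $E$ is a square with side between $5^{-k/2-1}$ and $5^{-k/2}$, then $|H^\tau(E)-h^\tau_k|\le C$ on $E$.*

*Proof:* Let $E\subset\tau$ be convex, and consider the descendants of generation $\lfloor k/2\rfloor$. Those meeting $\partial E$ have total area $O(5^{-k/4})$. On each of the others, the mean of $\epsilon_k$ has modulus $5^{-\lceil k/2\rceil}$. Hence $|\int_E\epsilon_k|\le C5^{-k/4}$, which gives convergence and continuity.

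Two tiles of generation $k$ that share a boundary segment have heights differing by at most 2, as one sees from the direction of the segment. A square of the stated size meets boundedly many tiles of generation $k$, so $h_k^\tau$ has bounded oscillation on it. Applying the preceding estimate inside each of those tiles proves the last assertion. ∎

**Lemma 2:** *Let $\tau,\tau'$ be tiles of generation 0, and let $U$ be a nonempty open subset of $\tau\cap\tau'$. If $h_k^\tau-h_k^{\tau'}$ is bounded above on $U$, uniformly in $k$, then $\tau$ and $\tau'$ have a common descendant inside $U$.*

*Proof:* For a positive tile $\rho=(Q,u,+)$, let $\mathcal C(\rho)$ be the set of limits of nested sequences of positive descendants starting at $\rho$. The two positive daughters form a rectangle with center $o=Q+(-1+3i/2)v$, and (5.1) gives

$$\mathcal C(\rho)=\Big\{o+\frac{3-i}{10}\,v\sum_{k\ge0}\pm(2-i)^{-k}\Big\}.$$

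Since $|2-i|>2$, the two halves of this Cantor set are disjoint. Let $\gamma_k$ be their distance when $\rho$ has generation $k$. Any two points of $\mathcal C(\rho)$ can be joined within the set by finitely many steps of length at most $\gamma_k$, and the halves are its components for slightly shorter steps. The centers of the halves determine $o$ and $\pm v$. So $\mathcal C(\rho)$ determines the two positive daughters of $\rho$.

Choose a positive descendant $\rho\subset U$ of $\tau$, and let $x\in\mathcal C(\rho)$. By hypothesis, for every $k$ some descendant of $\tau'$ of generation $k$ contains $x$ and has height at least $k-C$. Such a tile has boundedly many negative ancestors. By König's lemma, $x\in\mathcal C(\rho')$ for some positive descendant $\rho'$ of $\tau'$.

There are countably many $\rho'$. By Baire's theorem, one set $\mathcal C(\rho')$ contains $\mathcal C(\rho_1)$ for a positive descendant $\rho_1$ of $\rho$, whose generation $k$ we may take as large as we like. The generation-$k$ pieces of $\mathcal C(\rho')$ are at least $\gamma_{k-1}>\gamma_k$ apart. Thus $\mathcal C(\rho_1)$ lies in a single piece $\mathcal C(\rho_1')$. These two compact sets are congruent, so they are equal. Hence $\rho_1$ and $\rho_1'$ have the same positive daughters. ∎

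**Lemma 3:** *Two lattice tiles $A,B$ of the same generation whose interiors meet have a common descendant.*

*Proof:* We first show that it suffices to find descendants of $A$ and $B$ lying on the same side of a common boundary segment.

Such a segment has direction $j\theta$ modulo $\pi/2$ for a unique $j$. In a generation $k\equiv j\pmod 2$, the tiles along it meet it with their legs and have class $j$. For large $k$, a descendant of $A$ and a descendant of $B$ therefore share a basic edge of $\Lambda_{k,j}$. Each of the edges $PM,MQ,QR$ of a tile is the oriented hypotenuse of a daughter, so two daughters share a hypotenuse and lie on the same side of it. If the orientations agree, these daughters coincide. If not, (3.2) cuts the hypotenuse into five equal pieces, oriented $(+,+,-,-,+)$ in one subdivision and $(-,+,+,-,-)$ in the other. The second pieces agree and give a common descendant.

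Now suppose that $A$ and $B$ have the same class. We may assume that their lattice is $\mathbb Z[i]$ and that they overlap inside $[0,1]^2$. A tile meets this square either in a thin triangle, *occupying* the side $PM$, or in a trapezoid, occupying the sides $MQ$ and $QR$. Name the tiles so that the piece of $A$ is thin if that of $B$ is. By symmetry, we may assume that $A$ is positive and that its edge $PM$ or $MQ$ is the bottom side.

Then $A$ has a daughter $\Delta$ with vertices $(0,0)$, $(\frac45,\frac25)$, $(1,0)$. Two subdivisions of $\Delta$ produce, among others, the interior edges

$$e_1=\big[(\tfrac25,\tfrac15),(\tfrac45,\tfrac15)\big],\qquad e_2=\big[(\tfrac45,0),(\tfrac45,\tfrac25)\big],\qquad e_3=\big[(\tfrac35,\tfrac15),(\tfrac{14}{25},\tfrac3{25})\big].$$

We find a common segment in each case.

1. If $B$ occupies the bottom side, use that side.
2. If $B$ is positive and occupies the right side, its daughter there is a quarter turn of $\Delta$. The long leg of this daughter contains the short leg of $\Delta$, which is an interior edge of $A$.
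3. If $B$ is negative and occupies the right side, its daughter there is the reflection of $\Delta$ in $x+y=1$. The reflected edge $e_2$ overlaps $e_1$.
4. Suppose $B$ occupies both the top and the left side. If $B$ is negative, its hypotenuse lies on $y=2x-1$ and contains $e_3$. If $B$ is positive, it lies above its hypotenuse $y=x/2$. Then the piece of $A$ must be a trapezoid, and the long leg of $\Delta$ is an interior edge of $A$ on that hypotenuse.
5. Otherwise both pieces are thin, and $B$ occupies the top or the left side. They overlap only if $B$ is positive and on the left. This is case 2 with the roles exchanged.

Finally, let the classes be arbitrary. The difference of the classes of overlapping descendants is even, and it changes by at most 2 per generation. If it ever vanishes, we are in the case just treated. Otherwise it keeps one sign, and Lemma 2 applies. ∎

We now attach a martingale to the tiles $A,B$ of Theorem 4. Let $d$ be the class of $A$ minus that of $B$. The *squares of level $s$* are those of the standard grid of mesh $5^{-s}$. For a grid square $G\subset A\cap B$, put

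$$X(G)=d+H^A(G)-H^B(G).$$

Along the nested squares containing a uniformly chosen point, $X$ is a martingale. By Lemma 1, its value at level $s$ is within a constant of the difference of the classes in generation $2s$. In particular, its increments are bounded.

Call $G$ *$N$-flat* if $|X(G')-X(G)|\le1/N$ for all grid squares $G'\subset G$ at most $N$ levels finer. The constants below do not depend on $A$, $B$ or $G$.

**Lemma 4:** *(i) For each $\eta>0$ there is an $N$ with the following property. Every $N$-flat square of level $s$ contains descendants $\rho$ of $A$ and $g\rho$ of $B$, of generation at most $2s+N$. Here $g$ is an orientation-preserving isometry moving each point of $\rho$ by at most $\eta\operatorname{diam}\rho$.*

*(ii) There are $\eta_0,\phi_0>0$ and $N_0$ with the following property. Let $\rho$ and $g\rho$ be descendants of $A$ and $B$, where $g$ preserves orientation and rotates by at most $\phi_0$. If a square $G\subset\rho\cap g\rho$ of level $s$ contains a point $x$ with $\eta_0/10\le5^s|g(x)-x|\le\eta_0$, then $G$ is not $N_0$-flat.*

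*Proof:* In both parts we rescale $G$ to be the unit square, so that generation $2s$ becomes generation 0.

(i) Suppose there are counterexamples with $N\to\infty$. In each, choose descendants of $A$ and $B$ of generation 0 whose overlap within $G$ has area at least $c$. Pass to a subsequence along which they converge to tiles $\tau,\tau'$. By flatness and Lemma 1, $H^\tau-H^{\tau'}$ has the same value on all grid squares in the interior of $G\cap\tau\cap\tau'$. So $h_k^\tau-h_k^{\tau'}$ is uniformly bounded on a smaller open set. Lemma 2 gives a common descendant there. The corresponding descendants in the counterexamples converge to it, which is a contradiction.

(ii) Some descendant of $\rho$ of generation 0 contains a disk in $G$ of a fixed radius $r_0$. Fix a small $\eta_0$, and suppose there are counterexamples with $\phi_0\to0$ and $N_0\to\infty$. In the limit we obtain a tile $\tau$, a vector $t$ with $\eta_0/10\le|t|\le\eta_0$, and a number $c'$ such that

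$$H^\tau(E)-H^\tau(E-t)=c'$$

for all grid squares $E$ in a disk of radius $r_0/2$. By additivity and continuity, this holds for all squares parallel to the axes in that disk.

Choose $k$ with $5^{-(k+1)/2}<|t|\le5^{-k/2}$. Following positive daughters, we find a point $x$ within $r_0/8$ of the center with $h_k^\tau(x)\ge k-C$. For $|n|\le r_0/(8|t|)$, let $E_n$ be the square of side $|t|$ centered at $x+nt$. The numbers $H^\tau(E_n)$ form an arithmetic progression. All are at most $k+C$, and the middle one is at least $k-C$. Therefore all are at least $k-C$, with a larger $C$.

It follows that at least $c\,5^{k/2}$ descendants of generation $k$ have height at least $k-C$. But such descendants have boundedly many negative ancestors, so there are at most $Ck^C2^k$ of them. Since $2<\sqrt5$, this is impossible if $\eta_0$ is small enough. ∎

Call a square *absorbed* if it lies in a common descendant of $A$ and $B$. Fix a constant $\kappa$ that exceeds by at least 3 both the bound on the increments of $X$ and the bound on its distance from the class difference. Put

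$$\delta(n)=\operatorname{dist}\big(n\theta,\tfrac\pi2\mathbb Z\big),\qquad w(y)=1+\max\{\ln(1/\delta(n)):\ n\in\mathbb Z\setminus\{0\},\ |n-y|\le\kappa\}.$$

**Lemma 5:** *Start the martingale at a square $G$ with $X(G)=y$. If $|y|\le\kappa$, then with probability at least $c$ it reaches an absorbed square within $C$ steps. If $|y|>\kappa$, then with probability at least $c$ it leaves $(y-c,y+c)$ within $Cw(y)$ steps.*

*Proof:* Let $G$ have level $s$. If $|y|\le\kappa$, take overlapping descendants of generation $2s+6$ at the center of $G$. They lie inside $G$, and their classes differ by a bounded amount. Up to similarity there are only finitely many such pairs of lattice tiles, so Lemma 3 proves the first assertion.

Let $|y|>\kappa$. Fix $\eta$ small compared with $\eta_0$ and $\phi_0$, and take $N$ from Lemma 4(i). If $G$ is not $N$-flat, we are done. Otherwise we obtain $\rho$ and $g$. By flatness, the difference $n$ of the classes of $\rho$ and $g\rho$ satisfies $|n-y|\le\kappa$, so $n\ne0$. Thus $g$ is a rotation through an angle of modulus between $\delta(n)$ and $C\eta$.

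On a fixed proportion of $\rho$ we therefore have

$$\operatorname{dist}(x,\partial\rho)\ge c\operatorname{diam}\rho,\qquad c\,\delta(n)\operatorname{diam}\rho\le|g(x)-x|\le\eta\operatorname{diam}\rho.$$

For each such $x$, choose $s'$ with $\eta_0/10\le5^{s'}|g(x)-x|\le\eta_0$. Then $s'\le s+Cw(y)$. Since $\eta$ is small, the square of level $s'$ at $x$ lies in $\rho\cap g\rho$. By Lemma 4(ii) it is not $N_0$-flat.

The maximal squares obtained in this way have disjoint interiors and cover a fixed proportion of $G$. Each contains a square, at most $N_0$ levels finer, on which $|X-y|\ge1/(2N_0)$. ∎

*Proof of Theorem 4:* Let $q$ be a large denominator of a convergent of $2\theta/\pi$, and let $L=\lfloor q/2\rfloor$. The points $2n\theta/\pi$, for $0\le n<q$, are at least $1/(2q)$ apart modulo 1. Hence $\sum_{0<n<q}\ln(1/\delta(n))\le Cq$, and

$$\sum_{|n|\le L}\ \sup_{|y-n|\le1}w(y)\le CL. \tag{5.2}$$

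The squares of level $s_0=\lceil\log_5L\rceil$ inside $A\cap B$ cover all of it except an area $O(1/L)$. Start the martingale at one of them, with value $Y_0=d+O(\ln L)$.

Run it in blocks. A block starting from $|y|\le\kappa$ has the fixed length given by Lemma 5. A block starting from $|y|>\kappa$ ends when $X$ leaves $(y-c,y+c)$, or after $Cw(y)$ steps if that comes first. Stop at the end of the first block at which the square is absorbed or $|X|\ge L$. The values $Y_0,Y_1,\dots$ at the ends of the blocks, held constant after stopping, form a martingale with bounded increments.

Each block of the first kind leads to absorption with probability at least $c$, so the expected number of such blocks is bounded. A block of the second kind changes $X$ by less than $\kappa$, so it cannot change its sign. Consequently

$$\mathbb E|Y_i|\le|Y_0|+C\quad\text{for all } i. \tag{5.3}$$

The probability of stopping with $|X|\ge L$ is thus at most $(|Y_0|+C)/L$.

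For an integer $n$, let $\psi_n$ be the convex function with $\psi_n(0)=\psi_n'(0)=0$ whose second derivative is the indicator of $[n-\kappa-1,n+\kappa+1]$. Then $0\le\psi_n(y)\le C|y|$. No block decreases the conditional expectation of $\psi_n$. By Lemma 5, a block of the second kind starting within 1 of $n$ increases it by at least a positive constant. By (5.3), the expected number of these blocks is at most $C(|Y_0|+1)$.

Multiplying by their lengths and using (5.2), we find that the expected number of steps before stopping is at most $CL(|Y_0|+1)$. By Markov's inequality, the square is absorbed within $L^2$ steps, except with probability $C(|Y_0|+1)/L$. The absorbing tile then has generation at most $2(s_0+L^2)\le3L^2$. ∎

## §6. The spectrum of the pinwheel tiling

The invariant measure of the pinwheel [R1, R2] is the image of a measure $\mu$ on hierarchies. Under $\mu$, the tile of generation $-n$ containing the origin is $g(S-x)$. Here $S$ is a fixed tile of that generation, $g$ is uniform in $O(2)$, and $x$ is independent and uniform in $S$.

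Let $\mathcal F_n$ be the space of bounded functions of this tile. These spaces increase with $n$, and their union is dense in $L^2(\mu)$.

**Theorem 5:** *The pinwheel tiling has purely singular continuous spectrum. Its diffraction measure is the sum of an atom at the origin and a singular continuous measure.*

*Proof:* The spectrum is continuous by [R2]. Suppose that it has an absolutely continuous part. Applying a spectral projection, we obtain $f\in L^2(\mu)$ with $\|f\|=1$ such that $\sigma_f$ has bounded density and bounded support. We construct a periodic pattern that correlates with $f$, and then show that no such pattern can exist.

Let $L\to\infty$ through the integers of Theorem 4, and put $m=4L^2$.

**Step 1: periodic patterns.** Let $\mathcal P_0$ be a tiling of the plane by lattice tiles of generation $-m$ and class 0, periodic under $2\Lambda_{-m,0}$. For instance, cut rectangles along their diagonals. For even $j$, the tiling $\mathcal P_j=e^{ij\theta}\mathcal P_0$ consists of lattice tiles of class $j$.

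Given $\varphi\in\mathcal F_k$ with $k\le L^2$, define

$$\Psi_j(g,x)=\varphi\big(g(\tau-x)\big),$$

where $\tau$ is the descendant of generation $-k$ in $\mathcal P_j$ that contains $x$. The period lattices of these functions are commensurable. We take their inner products by averaging over $g\in O(2)$ and over the plane.

The map $\varphi\mapsto\Psi_j$ is a linear isometry. Rotating the plane shows that $\langle\Psi_j,\Psi_{j'}\rangle$ depends only on $j-j'$. Each tile of $\mathcal P_0$ meets boundedly many tiles of $\mathcal P_j$, so Theorem 4, rescaled, gives

$$\|\Psi_j-\Psi_0\|^2\le C\|\varphi\|_\infty^2\,(|j|+\ln L)/L.$$

Fix $\varphi_0\in\bigcup\mathcal F_k$ with $\|\varphi_0-f\|\le1/20$. Choose $\varepsilon>0$ so that, for $\varphi_0$ and all large $L$, we have $\|\Psi_j-\Psi_0\|\le1/4$ when $|j|\le\varepsilon L$. By linearity, *every* $\varphi\in\bigcup\mathcal F_k$ with $\|\varphi-f\|\le1/20$ satisfies, for large $L$,

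$$\|\Psi_j-\Psi_0\|\le1/2\qquad(|j|\le\varepsilon L). \tag{6.1}$$

Write $\langle\Psi_j,\Psi_0\rangle=\int e^{ij\omega}d\chi(\omega)$, where $\chi$ is a positive measure on $[-\pi/2,\pi/2]$ of mass $\|\varphi\|^2>0.9$. The mean of $|e^{ij\omega}-1|^2$ over even $j\in[0,\varepsilon L]$ is at least 1 when $|\omega|>C/(\varepsilon L)$. By (6.1), this range has mass at most $1/4$. Hence

$$\chi\{|\omega|\le C/(\varepsilon L)\}\ge1/2. \tag{6.2}$$

Let $p(j)$ be the distribution of the height after $10m$ subdivisions of a positive tile, and put

$$\Phi=\sum_{|j|\le m^{2/3}}p(j)\Psi_j.$$

The central limit theorem for the two-state chain of signs, whose asymptotic variance is $2/3$, shows that the omitted probability tends to zero. It also gives $\sum p(j)e^{ij\omega}=e^{-10m\omega^2/3}+o(1)$, uniformly on the range in (6.2). Therefore

$$\|\Phi\|\ge c_0>0$$

for large $L$, where $c_0$ depends on $\varepsilon$ but not on $\varphi$. We now fix $\varphi$ with $\|\varphi-f\|\le\min(1/20,c_0/2)$.

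**Step 2: a lower bound for the correlation.** Put $m'=m+2\lceil m^{3/4}\rceil$ and $n=m'+10m$. Let $S$ be a positive lattice tile of generation $-n$ and class 0. By the description of $\mu$, bounded functions on $O(2)\times S$ are elements of $\mathcal F_n$. We mark their inner products in $L^2(\mu)$ with a subscript.

Let $J(x)$ be the class of the descendant of $S$ of generation $-m'$ containing $x$. Its distribution is $p$. The class of the descendant of generation $-m$ containing $x$ differs from $J(x)$ by $O(m^{3/8})=o(L)$ on average. Apply Theorem 4 to this descendant and the tiles of $\mathcal P_J$ that it meets. Averaging over the descendants gives

$$\|\varphi-\Psi_J\|_\mu\to0.$$

All the $\Psi_j$ with $|j|\le m^{2/3}$ are periodic under

$$\Gamma=2\cdot5^{\lceil m^{2/3}\rceil}\Lambda_{-m,0},$$

because $e^{2i\theta}=(2+i)/(2-i)$. A cell of $\Gamma$ is negligible in size compared with a tile of generation $-m'$. So the mean of $\Psi_j\overline\Phi$ over $O(2)$ and such a tile is $\langle\Psi_j,\Phi\rangle+o(1)$, uniformly for these $j$. It follows that

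$$\langle\varphi,\Phi\rangle_\mu=\|\Phi\|^2+o(1),\qquad\|\Phi\|_\mu=\|\Phi\|+o(1).$$

By the choice of $\varphi$, we have $|\langle f,\Phi\rangle_\mu|\ge c_0^2/2-o(1)$.

Let $\ell=5^{n/2}$. Take a fixed smooth cutoff, compactly supported in the interior of a tile of generation 0, and dilate it by $\ell$ to obtain a function $W$ on $S$. Since $|\Phi|\le\|\varphi\|_\infty$, we can choose the cutoff so that

$$|\langle f,W\Phi\rangle_\mu|\ge c_0^2/4-o(1). \tag{6.3}$$

**Step 3: an upper bound for the correlation.** Expand $\Phi$ in a Fourier series on $\mathbb C/\Gamma$. This gives

$$W\Phi=\sum_{\eta\in\Gamma^*}\Xi_\eta,\qquad \Xi_\eta=W(x)\,c_\eta(g)\,e^{2\pi i\eta\cdot x},\qquad\sum\|c_\eta\|^2\le C.$$

Let $\nabla^2$ be the Laplacian of the translation action. In the spectral representation it is multiplication by $-4\pi^2|\xi|^2$. Since $W$ vanishes near $\partial S$, it acts on $\Xi_\eta$ as the ordinary Laplacian in $x$. Therefore

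$$\big\|(\nabla^2+4\pi^2|\eta|^2)^2\,\Xi_\eta\big\|_\mu\le C(1+|\eta|)^2\ell^{-2}\|c_\eta\|. \tag{6.4}$$

Let $\sigma_f$ be supported in $|\xi|\le r_1$. If $|\eta|>r_1+1$, then (6.4) gives

$$|\langle f,\Xi_\eta\rangle_\mu|\le C|\eta|^{-2}\ell^{-2}\|c_\eta\|.$$

If $|\eta|\le r_1+1$, split $f$ spectrally along the set $\big||\xi|^2-|\eta|^2\big|\le\ell^{-1/2}$. This set has area at most $2\pi\ell^{-1/2}$, so the part of $f$ on it has norm $O(\ell^{-1/4})$. By (6.4), the other part contributes $O(\ell^{-1}\|c_\eta\|)$. In all cases,

$$|\langle f,\Xi_\eta\rangle_\mu|\le C\ell^{-1/4}(1+|\eta|)^{-2}\|c_\eta\|.$$

The lattice $\Gamma$ has covolume $5^{m+o(m)}$, and $n\ge11m$. By the Cauchy–Schwarz inequality,

$$|\langle f,W\Phi\rangle_\mu|\le C\ell^{-1/4}\Big(\sum_{\eta\in\Gamma^*}(1+|\eta|)^{-4}\Big)^{1/2}\le5^{-11m/8+m/2+o(m)}\to0.$$

This contradicts (6.3). The assertion about diffraction follows from §2. ∎

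## §7. Conclusions

We have proved the following about the family $Til(z)$.

1) A rational tiling has finite local complexity exactly when its area expansion factor is a Pisot number. This happens for the integers, for $1/3$ and for $14/5$, and in no other case. The first conjecture of [Sa] therefore has precisely one counterexample.

2) If $z$ and $\theta/\pi$ are irrational, the spectrum is of Lebesgue type. This proves the second conjecture of [Sa].

3) The pinwheel has purely singular continuous spectrum. Rotational invariance alone thus does not give absolute continuity, and Grimm's question about an absolutely continuous component has a negative answer.

We have not determined the spectral type for rational $z\ne1$, or for the countably many irrational $z$ with $\theta/\pi$ rational. Nor does Theorem 5 decide whether an individual circle carries positive mass in the diffraction of the pinwheel.
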